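\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\hH}{\widehat H}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\len}{length}

\begin{document}

\title{A note on Witt vectors and the Artin representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

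\begin{abstract}
Let $K$ be a complete discretely valued field of mixed characteristic with
perfect residue field $k$, and $L/K$ a finite Galois extension with group $G$.
We embed $W(\cO_L)$ in $W(\cO_K)[G]$ and show that the cokernel is a
$W(k)$-lattice whose character is the Swan character. This describes the Galois
cohomology of the Witt vectors of $\cO_L$ in every degree. It also gives, in
mixed characteristic, a direct construction of the Artin representation, as
asked for by Weil.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this note is the Galois module formed by the Witt vectors of a
ring of $p$-adic integers. Let $K$ be a complete discretely valued field of
characteristic $0$ whose residue field $k$ is perfect of characteristic $p$,
and let $L/K$ be a finite Galois extension with group $G$. We are concerned
with two questions. The first is to describe the groups $H^i(G,W_n(\cO_L))$ as
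$n$ grows. Hesselholt \cite{Hes04} conjectured that they form a pro-zero system
when $i=1$, and Hogadi and Pisolkar \cite{HP11} proved this (see also
\cite{Ong12}). Their theorem is confined to degree one.

The second question is much older. Artin \cite{Art31} showed that a certain
class function built from the ramification groups is a character of $G$, and
Weil \cite{Wei46} asked for a direct construction of the corresponding
representation. Serre \cite{Ser60} proved that it can be realized over $\Q_\ell$
for $\ell\neq p$, though not always over $\Q$, and Fontaine \cite{Fon71} proved
that it can be realized over $W(k)[1/p]$. These are existence theorems,
obtained through character theory. For local fields of characteristic $p$ there
are actual constructions, by Katz \cite{Kat86} in the cohomology of a cover of
the projective line, and by Laumon \cite{Lau87} using the local Fourier
transform. They depend on geometry over the residue field. Deligne's comparison
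\cite{Del84} carries them to characteristic $0$, but only when the ramification
of $L/K$ is bounded in terms of $v_K(p)$. We know of no earlier construction
that applies to an arbitrary extension of $p$-adic fields. Our aim is to answer
both questions by one exact sequence, for every $p$ and every $L/K$.

To describe it, suppose for simplicity that $L/K$ is totally ramified of
$p$-power degree. Choose any $W(k)$-linear retraction
$r\colon W(\cO_L)\to W(\cO_K)$, and send $x\in W(\cO_L)$ to
$\sum_{g\in G}r(g^{-1}x)\,g$. Our main result is that this map fits in an exact
sequence
\[
0\longrightarrow W(\cO_L)\longrightarrow W(\cO_K)[G]\longrightarrow S
\longrightarrow 0,
\]
where $S$ is free of finite rank over $W(k)$ and its character is the Swan
character of $G$. The same holds for any $L/K$ once $r$ is suitably chosen on
the tame part (see Definition \ref{admissible}). Thus the Swan representation
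measures the failure of the normal basis theorem for $W(\cO_L)$. The Artin
representation is obtained by adding an explicit ideal of $W(k)[G]$. For the
first question, we show that the pro-system $H^i(G,W_n(\cO_L))$ is isomorphic
to the constant system $\hH^{i-1}(G,S)$ for all $i\geq1$. We also show that a
Frobenius twist of $S$ is a direct summand of $W_n(\cO_L)$ for large $n$.

The proof uses neither Artin's theorem nor the Hasse--Arf theorem, so these and
Fontaine's theorem follow from it. The construction has two limitations. It
involves the choice of $r$, much as Katz's involves a uniformizer, so we obtain
a well-defined isomorphism class of lattices but not a functor. Also, the
ramification groups give us the character of $S$, but we do not classify the
lattice itself. We derive closed formulas for the cohomology in two cases (see
Examples \ref{cyclic} and \ref{weak}).

\section{Preliminaries and the Main Result}

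\subsection{The Artin and Swan characters}
Put $\Lambda=W(k)$, and let $\varphi$ be its Frobenius automorphism. For a
finite extension $F$ of $K$, we write $\cO_F$, $\m_F$, $k_F$, $v_F$ and $\pi_F$
for the ring of integers, the maximal ideal, the residue field, the normalized
valuation and a uniformizer. A \emph{lattice} is a $\Lambda[G]$-module that is
free of finite rank over $\Lambda$. Lengths are taken over $\Lambda$, and
$\hH^i$ denotes Tate cohomology.

Let $P\subset I\subset G$ be the wild inertia and inertia groups, and put
$f=[k_L:k]$. For $1\neq g\in P$ set
\[
t(g)=v_L\bigl(g(\pi_L)/\pi_L-1\bigr)\geq1 .
\]
The \emph{Swan character} is the class function given by
\begin{equation}\label{swan}
\sw_G(g)=
\begin{cases}
0 & \text{if } g\notin P,\\
-f\,t(g) & \text{if } 1\neq g\in P,\\
f\sum_{1\neq h\in P}t(h) & \text{if } g=1.
\end{cases}
\end{equation}
The \emph{Artin character} is $a_G=\sw_G+\reg_G-\reg_{G/I}$, where $\reg$
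denotes the regular character. Since $t$ is invariant under conjugation by $G$,
we have $\sw_G=\Ind_I^G\sw_I$. We recall the classical results for comparison
only; they are not used below.

\begin{theorem}[\cite{Art31}, \cite{Ser60}, \cite{Fon71}]\label{classical}
The functions $a_G$ and $\sw_G$ are characters of representations of $G$. These
representations can be realized over $\Q_\ell$ for each $\ell\neq p$, and over
$\Lambda[1/p]$.
\end{theorem}

What we do need from ramification theory is elementary.

\begin{lemma}\label{ramification}
Let $1\neq\sigma\in P$. Put $t=t(\sigma)$, $F=L^{\langle\sigma\rangle}$ and
$L'=L^{\langle\sigma^p\rangle}$.
\begin{enumerate}
\item $v_{L'}(\sigma(\pi_{L'})/\pi_{L'}-1)=t$.
\item Suppose that $c\in I$ has order $m$ prime to $p$ and commutes with
$\sigma$. Then $c$ acts on $\m_F/\m_F^2$ by a primitive $m$-th root of unity,
and $m$ divides $t$.
\end{enumerate}
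\end{lemma}

\begin{proof}
By \cite[IV, Proposition 3]{Ser79}, the left side of (1) is the average of
$t(\sigma h)$ over $h\in\langle\sigma^p\rangle$. Each $\sigma h$ generates
$\langle\sigma\rangle$, so it lies in the same ramification groups as $\sigma$.
This gives (1). By \cite[IV, Proposition 7]{Ser79}, $c$ acts on $\m_L/\m_L^2$
by a primitive $m$-th root of unity $\zeta$. It acts on $\m_F/\m_F^2$ by
$\zeta^{[L:F]}$, and $[L:F]$ is a power of $p$. Finally, conjugating $\sigma$
by $c$ multiplies the nonzero class of $\sigma(\pi_L)/\pi_L-1$ in
$\m_L^t/\m_L^{t+1}$ by $\zeta^t$ \cite[IV, Proposition 9]{Ser79}. Hence
$\zeta^t=1$.
\end{proof}

\subsection{Witt vectors and admissible maps}
We write $W(R)$ for the $p$-typical Witt vectors of a ring $R$, $V$ for the
Verschiebung, $[x]$ for the Teichm\"uller representative, and
$W_n(R)=W(R)/V^nW(R)$. For an ideal $\mathfrak a\subset R$, let $W(\mathfrak a)$
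be the ideal of vectors whose components all lie in $\mathfrak a$. The additive
group of big Witt vectors is the multiplicative group $1+TR[\![T]\!]$, and the
projection
\begin{equation}\label{big}
1+TR[\![T]\!]\longrightarrow W(R),\qquad
\prod_{m\geq1}(1-a_mT^m)\longmapsto(a_1,a_p,a_{p^2},\dots)
\end{equation}
is a functorial group homomorphism. On $\Z_{(p)}$-algebras it has a functorial
section, which is again a group homomorphism. See \cite[\S1]{Hes15}.

There is a unique ring homomorphism $W(k_L)\to W(W(k_L))$ with ghost components
$(\varphi^n)_{n\geq0}$. It makes $W(\cO_L)$ a $W(k_L)$-algebra, on which $G$
acts semi-linearly, and we have $aV(x)=V(\varphi(a)x)$ for $a\in W(k_L)$. In
particular $W(\cO_L)$ is a $\Lambda[G]$-module. For a subgroup $H$ we have
$W(\cO_L)^H=W(\cO_{L^H})$.

For a $\Lambda[G]$-module $M$, let $M^{(n)}$ denote $M$ with $\Lambda$ acting
through $\varphi^n$. Then $V^n\colon W(\cO_L)^{(n)}\to W(\cO_L)$ is
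$\Lambda[G]$-linear, and $V^nW(\cO_L)/V^{n+1}W(\cO_L)\simeq\cO_L^{(n)}$. It
follows that, if $\mathcal B$ is a $\Lambda$-basis of $\cO_L$, then each
$x\in W(\cO_L)$ has a unique $V$-adically convergent expansion
\begin{equation}\label{expansion}
x=\sum_{n\geq0}\sum_{b\in\mathcal B}a_{n,b}(x)\,V^n[b],
\qquad a_{n,b}(x)\in\Lambda .
\end{equation}
So $W_n(\cO_L)$ is a lattice, and $W(\cO_L)$ is a product of copies of
$\Lambda$. In particular $W(\cO_L)$ is torsion-free and $p$-adically complete.
(Complete will always include separated.)

For a $\Lambda$-module $Y$, put $Y[G]=Y\otimes_\Lambda\Lambda[G]$, with $G$
acting by left multiplication on the second factor. We call such modules
\emph{induced}. Their Tate cohomology vanishes for every subgroup of $G$. For
any $\Lambda[G]$-module $M$ there is a bijection
\begin{equation}\label{adjunction}
\Hom_\Lambda(M,Y)\xrightarrow{\ \sim\ }\Hom_{\Lambda[G]}(M,Y[G]),
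\qquad r\longmapsto\iota_r,
\end{equation}
where $\iota_r(x)=\sum_{g\in G}r(g^{-1}x)\,g$.

\begin{definition}\label{admissible}
A $\Lambda$-linear map $r\colon W(\cO_L)\to W(\cO_K)$ is \emph{admissible} if
$\iota_r\colon W(\cO_L)\to W(\cO_K)[G]$ is bijective on $P$-invariants.
\end{definition}

The condition involves only the restriction of $r$ to $W(\cO_E)$, where $E=L^P$
is the maximal tame subextension. If $G=P$, every $\Lambda$-linear retraction
onto $W(\cO_K)$ is admissible.

\begin{lemma}\label{existence}
Admissible maps exist.
\end{lemma}

\begin{proof}
Since $E/K$ is tamely ramified, Noether's theorem (\cite{Noe32}; see also
\cite[Theorem 1.1]{Koc04}) says that $\cO_E$ is free of rank one over
$\cO_K[G/P]$. Let $\alpha$ be a generator, and let $b_1,\dots,b_e$ be a
$\Lambda$-basis of $\cO_K$. The elements $b_j\gamma(\alpha)$, for
$\gamma\in G/P$, form a $\Lambda$-basis of $\cO_E$. As $\cO_L/\cO_E$ is
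torsion-free, we can extend them to a basis $\mathcal B$ of $\cO_L$. In the
notation of \eqref{expansion}, define
\[
r(x)=\sum_{n\geq0}\sum_{j=1}^e a_{n,b_j\alpha}(x)\,V^n[b_j].
\]
The elements of $W(\cO_E)$ are exactly those whose expansion involves only the
$V^n[b_j\gamma(\alpha)]$, and $G$ permutes these vectors. So for
$x\in W(\cO_E)$ and $g\in G$ we have
$r(g^{-1}x)=\sum_{n,j}a_{n,b_jg(\alpha)}(x)V^n[b_j]$. Hence $\iota_r$ identifies
$W(\cO_E)$ with the module of all functions $G/P\to W(\cO_K)$, which is
$W(\cO_K)[G]^P$.
\end{proof}

\subsection{The main theorem}
Fix an admissible map $r$, and define the $\Lambda[G]$-module
\begin{equation}\label{defS}
S=S_{L/K}:=\operatorname{coker}\bigl(\iota_r\colon W(\cO_L)\to W(\cO_K)[G]\bigr).
\end{equation}

\begin{theorem}\label{main}
\begin{enumerate}
\item The map $\iota_r$ is injective and $S$ is a lattice. Its isomorphism class
does not depend on $r$. If $H$ is a normal subgroup of $G$, then
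$(S_{L/K})^H\simeq S_{L^H/K}$.
\item The character of $S$ is $\sw_G$. Consequently the character of the lattice
$S\oplus\ker(\Lambda[G]\to\Lambda[G/I])$ is $a_G$.
\item There is an integer $n_0$ such that, for each $n\geq n_0$, there are a
lattice $X_n$ and isomorphisms of $\Lambda[G]$-modules
\[
W(\cO_L)\simeq X_n\oplus W(\cO_K)[G]^{(n)},\qquad
W_n(\cO_L)\simeq X_n\oplus S^{(n)}.
\]
\item For every subgroup $H\subset G$ and every $i\in\Z$,
\[
\hH^i(H,W(\cO_L))\simeq\hH^{i-1}(H,S).
\]
If $m,n\geq n_0$, this group maps isomorphically onto the image of
\[
\hH^i(H,W_{n+m}(\cO_L))\longrightarrow\hH^i(H,W_n(\cO_L)).
\]
In particular, the pro-system $\{\hH^i(H,W_n(\cO_L))\}_n$ is isomorphic to the
constant system $\hH^{i-1}(H,S)$.
\end{enumerate}
\end{theorem}

\begin{remark}
We will see that $S^P=0$, so $\hH^0(G,S)=0$. Thus the case $H=G$, $i=1$ of (4)
is the theorem of Hogadi and Pisolkar \cite{HP11}.
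\end{remark}

\section{The Proof of the Main Theorem}

\subsection{Cohomology in degrees one and two}
In this subsection we collect the arithmetic input. The first statement is the
inverse limit form of the theorem of \cite{HP11}. We give a short proof from
Hilbert's Theorem 90.

\begin{lemma}\label{H1}
$H^1(H,W(\cO_L))=0$ for every subgroup $H\subset G$.
\end{lemma}

\begin{proof}
Let $F=L^H$, $A=\cO_F[\![T]\!]$ and $B=\cO_L[\![T]\!]$. Then
$B[1/p]=L\otimes_FA[1/p]$. By Galois descent, $H^1(H,B[1/p]^\times)$ injects
into the Picard group of $A[1/p]$, which is trivial because $A$ is factorial.
Since $\pi_L$ is a prime element of $B$, we have a decomposition of $H$-modules
\[
B[1/p]^\times=L^\times\times(1+TB).
\]
So $H^1(H,1+TB)=0$. The functorial section of \eqref{big} makes $W(\cO_L)$ a
direct summand of the $H$-module $1+TB$.
\end{proof}

Next we compute the trace in degree $p$. The argument is modelled on the
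computation of the norm on the unit filtration in \cite[V, \S3]{Ser79}.

\begin{prop}\label{degreep}
Let $F$ be a finite extension of $K$, and $L'/F$ a totally ramified cyclic
extension of degree $p$ with generator $\sigma$. Put
$t=v_{L'}(\sigma(\pi_{L'})/\pi_{L'}-1)$, $\Tr=1+\sigma+\dots+\sigma^{p-1}$ and
\[
Q=W(\cO_F)/\Tr W(\cO_{L'}).
\]
Let $Q^i$ be the image of $W(\m_F^i)$ in $Q$. Then $Q^t=0$, and taking the
zeroth Witt component induces $\Lambda$-linear isomorphisms
\[
Q^i/Q^{i+1}\xrightarrow{\ \sim\ }\m_F^i/\m_F^{i+1}\qquad(0\leq i<t).
\]
In particular $Q$ has finite length and is killed by $V^t$.
\end{prop}

\begin{proof}
By \cite[V, Lemma 4]{Ser79}, we have $\Tr(\m_{L'}^i)=\m_F^{s}$ with
$s=\lfloor(i+(p-1)(t+1))/p\rfloor$. Hence
\begin{equation}\label{traces}
\Tr(\m_{L'}^t)=\m_F^t,\qquad
\Tr(\m_{L'}^i)\subset\m_F^{i+1}\quad(0\leq i<t).
\end{equation}
Let $1\leq i\leq t$ and $x\in\m_{L'}^i$. The Witt vector $\Tr[x]$ is the image
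under \eqref{big} of the polynomial
\[
\prod_{j=0}^{p-1}\bigl(1-\sigma^j(x)T\bigr)
=1+\sum_{m=1}^{p-1}(-1)^me_mT^m+(-1)^p\Nm(x)T^p,
\]
where $\Nm$ is the norm of $L'/F$. We have $\Nm(x)\in\m_F^i$. For $0<m<p$, the
group $\Z/p$ acts freely on the set of its subsets with $m$ elements, so
$e_m\in\Tr(\m_{L'}^i)$. Now reduce the polynomial modulo $\m_F^i$ and modulo
$\m_F^{i+1}$, and use \eqref{traces}. We find that $\Tr[x]\in W(\m_F^i)$, and
that
\begin{equation}\label{leading}
\Tr[x]\equiv V\bigl[(-1)^{p-1}\Nm(x)\bigr]\pmod{W(\m_F^{i+1})}
\qquad\text{if } i<t.
\end{equation}
A Witt vector $(x_0,x_1,\dots)$ equals $\sum_nV^n[x_n]$, and $\Tr$ commutes
with $V$. Therefore $\Tr W(\m_{L'}^i)\subset W(\m_F^i)$ for $0\leq i\leq t$.

For $i=t$ this inclusion is an equality. Indeed, on each graded piece for the
$V$-adic filtration the trace is the surjection $\m_{L'}^t\to\m_F^t$, and both
modules are $V$-adically complete. So $Q^t=0$, and $Q$ is the cokernel of
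\[
\Tr\colon W(\cO_{L'})/W(\m_{L'}^t)\longrightarrow W(\cO_F)/W(\m_F^t).
\]
Filter both sides by the ideals $W(\m^i)$ and consider the graded maps. For
$i=0$ we get multiplication by $p$ on $W(k_F)$, which is injective with
cokernel $k_F$. For $0<i<t$, the components identify $W(\m^i)/W(\m^{i+1})$ with
the additive group $\prod_{n\geq0}\m^i/\m^{i+1}$, because
$\m^{2i}\subset\m^{i+1}$. By \eqref{leading}, the graded map is
\[
(x_0,x_1,\dots)\longmapsto(-1)^{p-1}\bigl(0,\Nm(x_0),\Nm(x_1),\dots\bigr).
\]
The norm induces the map $a\pi_{L'}^i\mapsto a^p\Nm(\pi_{L'})^i$ from
$\m_{L'}^i/\m_{L'}^{i+1}$ to $\m_F^i/\m_F^{i+1}$. This is bijective since $k_F$
is perfect. So the graded map is again injective, and the zeroth component
identifies its cokernel with $\m_F^i/\m_F^{i+1}$.

As all the graded maps are injective, their cokernels are the $Q^i/Q^{i+1}$.
Finally, the zeroth component of $Vx$ is $0$, so $VQ^i\subset Q^{i+1}$ for
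$i<t$.
\end{proof}

\begin{lemma}\label{H2}
$H^2(P,W(\cO_L))$ has finite length and is killed by a power of $V$.
\end{lemma}

\begin{proof}
We argue by induction on $|P|$, for all totally ramified Galois $p$-extensions
of $L^P$. If $P\neq1$, choose a normal subgroup $C\subset P$ of order $p$. By
Lemma \ref{H1}, the inflation-restriction sequence
\[
0\to H^2(P/C,W(\cO_{L^C}))\to H^2(P,W(\cO_L))\to H^2(C,W(\cO_L))
\]
is exact. Its maps commute with $V$. The induction hypothesis applies to the
first term. The last term is isomorphic to $\hH^0(C,W(\cO_L))$, to which
Proposition \ref{degreep} applies.
\end{proof}

\subsection{The finiteness and uniqueness of $S$}
We now prove Theorem \ref{main} (1). We will repeatedly use the fact that a
nonzero $k[P]$-module, of any dimension, has a nonzero invariant vector. Thus a
map of $k[P]$-modules is injective once it is injective on $P$-invariants.

The following notion is a variant of the injective hull, and Lemma \ref{unique}
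is the usual uniqueness argument for such hulls.

\begin{definition}
Let $M$ be a torsion-free, $p$-adically complete $\Lambda[G]$-module. A
\emph{hull} of $M$ is an exact sequence of $\Lambda[G]$-modules
$0\to M\to J\to X\to0$ in which $J$ is induced and $X$ is a lattice with
$X^P=0$.
\end{definition}

A hull splits over $\Lambda$, so $J$ is also torsion-free and complete.

\begin{prop}\label{hull}
The sequence
\begin{equation}\label{sequence}
0\longrightarrow W(\cO_L)\xrightarrow{\ \iota_r\ }W(\cO_K)[G]
\longrightarrow S\longrightarrow0
\end{equation}
is a hull of $W(\cO_L)$.
\end{prop}

\begin{proof}
Write $M=W(\cO_L)$ and $J=W(\cO_K)[G]$. Both are torsion-free, and
$H^1(P,M)=H^1(P,J)=0$ by Lemma \ref{H1}. So $(M/p)^P=M^P/p$ and
$(J/p)^P=J^P/p$. Since $r$ is admissible, $M/p\to J/p$ is bijective on
$P$-invariants, and hence injective. As $M$ is separated and $J$ is
torsion-free, it follows that $\iota_r$ is injective and that $S$ is
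torsion-free. The sequences $0\to M/p^n\to J/p^n\to S/p^n\to0$ are then exact.
Passing to the limit shows that $S$ is complete.

From $M^P\simeq J^P$ and $H^1(P,M)=0$ we get $S^P=0$. The connecting maps now
give
\begin{equation}\label{socle}
(S/p)^P\simeq H^1(P,S)[p]\simeq H^2(P,M)[p].
\end{equation}
By Lemma \ref{H2}, $Y=(S/p)^P$ has finite dimension over $k$. A $k$-linear
retraction $S/p\to Y$ gives, as in \eqref{adjunction}, a $P$-equivariant map
$S/p\to Y[P]$. It is injective on invariants, hence injective. So $S/p$ has
finite dimension. Being complete and torsion-free, $S$ is a lattice.
\end{proof}

\begin{lemma}\label{unique}
Let $0\to M\to J\to X\to0$ and $0\to M\to J'\to X'\to0$ be two hulls of $M$.
The identity of $M$ extends to a $\Lambda[G]$-linear map $u\colon J\to J'$, and
every such $u$ is bijective. In particular $X\simeq X'$.
\end{lemma}

\begin{proof}
Since $M\to J$ splits over $\Lambda$ and $J'$ is induced, $u$ exists by
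\eqref{adjunction}. We have $J^P=M^P=(J')^P$. As $H^1(P,J)=H^1(P,J')=0$, the
reduction $\bar u\colon J/p\to J'/p$ is bijective on $P$-invariants. So $\bar u$
is injective. Because $J/p$ is induced, \eqref{adjunction} shows that $\bar u$
has a $G$-equivariant retraction. The kernel of this retraction has no nonzero
$P$-invariants, so it is zero. Thus $\bar u$ is bijective. So is $u$, since $J$
and $J'$ are complete and torsion-free.
\end{proof}

Proposition \ref{hull} and Lemma \ref{unique} give the first two sentences of
Theorem \ref{main} (1). For any subgroup $H$, Lemma \ref{H1} gives an exact
sequence
\begin{equation}\label{invariants}
0\longrightarrow W(\cO_{L^H})\longrightarrow W(\cO_K)[G]^H
\longrightarrow S^H\longrightarrow0 .
\end{equation}
Suppose that $H$ is normal. Then the middle term is $W(\cO_K)[G/H]$. The wild
inertia group of $G/H$ is $PH/H$, and $S^{PH}=0$. So \eqref{invariants} is a
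hull of $W(\cO_{L^H})$, and $S^H\simeq S_{L^H/K}$ by Lemma \ref{unique}. This
proves Theorem \ref{main} (1).

\subsection{The character of $S$}
We first reduce Theorem \ref{main} (2) to the totally ramified case. Put
$\Lambda'=W(k_L)$ and $K'=L^I$. We have
$\Lambda'\otimes_\Lambda\Lambda'\simeq\prod_{G/I}\Lambda'$. The idempotents of
this ring split $\Lambda'\otimes_\Lambda W(\cO_L)$ into summands which $G/I$
permutes simply transitively. One summand is $W(\cO_L)$ with its own
$\Lambda'[I]$-module structure. Hence
\[
\Lambda'\otimes_\Lambda W(\cO_L)\simeq\Ind_I^GW(\cO_L)
\]
as $\Lambda'[G]$-modules. We have two hulls of this module over $\Lambda'$. One
is obtained from \eqref{sequence} by extending scalars. The other is obtained
by inducing the sequence \eqref{sequence} for $L/K'$; its cokernel has no
$P$-invariants because $P\subset I$ is normal in $G$. Lemma \ref{unique},
applied over $\Lambda'$, gives
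$\Lambda'\otimes_\Lambda S_{L/K}\simeq\Ind_I^GS_{L/K'}$. Since
$\sw_G=\Ind_I^G\sw_I$, it suffices to treat $L/K'$.

For the rest of this subsection we assume that $G=I$. Then $P$ is the unique
Sylow $p$-subgroup of $G$. Let $\chi$ be the character of $S$.

\begin{prop}\label{singular}
If the order of $g\in G$ is divisible by $p$, then $\chi(g)=\sw_G(g)$.
\end{prop}

\begin{proof}
Write $g=\sigma c=c\sigma$, where $1\neq\sigma\in P$ and $c$ has order $m$
prime to $p$. Let $t$, $F$ and $L'$ be as in Lemma \ref{ramification}. Put
$H=\langle\sigma^p\rangle$ and $C=\langle\sigma\rangle/H=\Gal(L'/F)$. Let
$\theta\in\Lambda$ be the Teichm\"uller lift of the scalar by which $c$ acts on
$\m_F/\m_F^2$. It is a primitive $m$-th root of unity. So any
$\Lambda[\langle c\rangle]$-module $X$ is the direct sum of the eigenspaces
$X_\lambda$ of $c$, where $\lambda$ runs over the powers of $\theta$.

The cyclotomic polynomials $\Phi_{p^j}$ are irreducible over $\Lambda[1/p]$.
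Hence the characteristic polynomial of $\sigma$ on $S_\lambda$ has the form
$\prod_{j\geq0}\Phi_{p^j}^{d_j}$. The sum of the roots of $\Phi_{p^j}$ is $1$
for $j=0$, is $-1$ for $j=1$, and is $0$ for $j\geq2$. So
$\tr(\sigma\mid S_\lambda)=d_0-d_1$. The $\Lambda[C]$-module $S_\lambda^H$
becomes isomorphic to $\Lambda^{d_0}\oplus\Lambda[\zeta_p]^{d_1}$ after
inverting $p$. Its Herbrand quotient therefore gives
\begin{equation}\label{herbrand}
\tr(\sigma\mid S_\lambda)=d_0-d_1
=\len\hH^0(C,S_\lambda^H)-\len\hH^{-1}(C,S_\lambda^H).
\end{equation}

The middle term of \eqref{invariants} is an induced $C$-module, and $c$ acts on
that sequence by automorphisms of $C$-modules. So we have $c$-equivariant
isomorphisms
\[
\hH^0(C,S^H)\simeq H^1(C,W(\cO_{L'})),\qquad
\hH^{-1}(C,S^H)\simeq\hH^0(C,W(\cO_{L'})).
\]
The first group vanishes by Lemma \ref{H1}, applied to $L'/F$. The second is the
module $Q$ of Proposition \ref{degreep}. By that proposition and Lemma
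\ref{ramification} (1), $Q$ has a $c$-stable filtration with graded pieces
$\m_F^i/\m_F^{i+1}$ for $0\leq i<t$. The $i$-th piece has length one, and $c$
acts on it by $\theta^i$. Now \eqref{herbrand} yields
\[
\chi(g)=\sum_\lambda\lambda\,\tr(\sigma\mid S_\lambda)
=-\sum_\lambda\lambda\,\len Q_\lambda=-\sum_{i=0}^{t-1}\theta^i .
\]
If $c=1$, this is $-t=\sw_G(g)$. If $c\neq1$, then $\theta\neq1$, while
$\theta^t=1$ by Lemma \ref{ramification} (2). So the sum is $0$. In this case
$g\notin P$, and $\sw_G(g)=0$ as well.
\end{proof}

It remains to consider an element $g$ of order prime to $p$. Since $S^P=0$, the
operator $\sum_{h\in P}h$ kills $S$, and so $\sum_{h\in P}\chi(gh)=0$. By
\eqref{swan} we also have $\sum_{h\in P}\sw_G(gh)=0$. Thus
\begin{equation}\label{coset}
\sum_{g'\in gP}(\chi-\sw_G)(g')=0 .
\end{equation}
By Proposition \ref{singular}, only the $g'$ of order prime to $p$ contribute.
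For such a $g'$, both $\langle g'\rangle$ and $\langle g\rangle$ are complements
to $P$ in $P\langle g\rangle$. By the Schur--Zassenhaus theorem they are
conjugate under $P$. As $g'$ and $g$ have the same image modulo $P$, the element
$g'$ is conjugate to $g$. So \eqref{coset} says that a positive multiple of
$(\chi-\sw_G)(g)$ vanishes. This proves Theorem \ref{main} (2).

\subsection{Witt vectors of finite length}
We return to an arbitrary $L/K$ and prove parts (3) and (4). Write
$M=W(\cO_L)$ and $J=W(\cO_K)[G]$, and regard $M$ as a submodule of $J$ through
$\iota_r$.

\begin{lemma}\label{extend}
There is an integer $n_0$ such that, for all $n\geq n_0$, the map
$V^n\colon M^{(n)}\to M$ extends to a $\Lambda[G]$-linear map $J^{(n)}\to M$.
\end{lemma}

\begin{proof}
The inclusion $M^{(1)}\subset J^{(1)}$ splits over $\Lambda$, and $J$ is
induced. So $V$ extends to a $\Lambda[G]$-linear map $v\colon J^{(1)}\to J$. It
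induces a $\varphi^{-1}$-semi-linear endomorphism $\bar v$ of $S$ that commutes
with $G$.

The images of the powers of $\bar v$ on $S/p$ stabilize to a $k[G]$-submodule
$Z$. Since $k$ is perfect, $\bar v$ is bijective on $Z$. Under \eqref{socle},
$\bar v$ corresponds to $V$, so it is nilpotent on $(S/p)^P$ by Lemma \ref{H2}.
Hence $Z^P=0$, and so $Z=0$. Thus $\bar v$ is nilpotent modulo $p$, and we can
choose $n_0$ with $\bar v^{\,n_0}(S)\subset|G|\,S$.

For $n\geq n_0$, write $\bar v^{\,n}=|G|\,w$ with $w\colon S^{(n)}\to S$ a
$\Lambda[G]$-linear map. Let $s\colon S\to J$ be a $\Lambda$-linear section of
the projection $q\colon J\to S$. Then $\tilde w=\sum_{g\in G}g\,s\,w\,g^{-1}$
is a $\Lambda[G]$-linear map $S^{(n)}\to J$ with $q\tilde w=\bar v^{\,n}$. The
map $v^n-\tilde wq\colon J^{(n)}\to J$ takes values in $\ker q=M$, and its
restriction to $M^{(n)}$ is $V^n$.
\end{proof}

Let $n\geq n_0$, and let $a\colon J^{(n)}\to M$ extend $V^n$. The injection
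$V^n\colon M^{(n)}\to M$ splits over $\Lambda$, since its cokernel
$W_n(\cO_L)$ is a lattice. By \eqref{adjunction}, there is a $\Lambda[G]$-linear
map $b\colon M\to J^{(n)}$ such that $bV^n$ is the inclusion
$M^{(n)}\subset J^{(n)}$. Now $0\to M^{(n)}\to J^{(n)}\to S^{(n)}\to0$ is a
hull, and $ba$ is the identity on $M^{(n)}$. By Lemma \ref{unique}, $ba$ is
bijective. Hence $a$ is injective and
\[
M=X_n\oplus a(J^{(n)}),\qquad\text{where } X_n=\ker b .
\]
Since $V^nM=a(M^{(n)})$, we obtain $W_n(\cO_L)\simeq X_n\oplus S^{(n)}$. In
particular $X_n$ is a lattice. This proves (3).

The isomorphism $\hH^i(H,M)\simeq\hH^{i-1}(H,S)$ comes from \eqref{sequence}.
By Lemma \ref{extend}, $V^n$ factors through an induced module when
$n\geq n_0$, so it acts as zero on every $\hH^i(H,M)$. We therefore have exact
sequences of abelian groups
\[
0\to\hH^i(H,M)\to\hH^i(H,W_n(\cO_L))\to\hH^{i+1}(H,M)\to0
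\qquad(n\geq n_0).
\]
The projection from level $n+m$ to level $n$ induces the identity on the left
term and $V^m$ on the right term. The latter is zero for $m\geq n_0$. This
gives (4), and Theorem \ref{main} is proved.

We end with three examples. The first shows that the twisted Swan lattice need
not be a summand of $\cO_L$ itself.

\begin{example}
Let $K=\Q_2$ and $L=\Q_2(\sqrt2)$, and let $\Z_2^-$ denote the sign
representation. The nontrivial automorphism has $t=2$, so
$S\simeq(\Z_2^-)^2$, whereas $\cO_L\simeq\Z_2\oplus\Z_2^-$. The ghost map
identifies $W_2(\cO_L)$ with
\[
\bigl\{(a+b\sqrt2,\ c+d\sqrt2)\in\cO_L^2\ :\ c\equiv a,\ d\equiv0\bmod2\bigr\}.
\]
Thus $W_2(\cO_L)\simeq\Z_2^2\oplus(\Z_2^-)^2$, and $S$ appears as a summand in
length two.
\end{example}

\begin{example}\label{cyclic}
Let $L/K$ be totally ramified and cyclic of degree $p^m$, with generator
$\sigma$ and upper ramification breaks $u_1<\dots<u_m$. A character of order
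$p^j$ has inner product $u_j$ with $\sw_G$ \cite[VI, Proposition 5]{Ser79}. So
the characteristic polynomial of $\sigma$ on $S$ is
$\prod_{j=1}^m\Phi_{p^j}^{u_j}$. In particular the $u_j$ are integers, as the
Hasse--Arf theorem asserts. We have $\hH^0(G,S)=0$. The group
$\hH^{-1}(G,S)=S/(\sigma-1)S$ has length $v_p(\det(1-\sigma\mid S))$, and
$\Phi_{p^j}(1)=p$. By Theorem \ref{main} (4) and periodicity,
\[
\len\hH^i(G,W(\cO_L))=
\begin{cases}
u_1+\dots+u_m & \text{if $i$ is even},\\
0 & \text{if $i$ is odd}.
\end{cases}
\]
\end{example}

\begin{example}\label{weak}
The vanishing in odd degrees does not persist for other groups. Suppose that
$G=P\neq1$ and that $t(g)=1$ for all $g\neq1$. The different of $L/K$ is
$\m_L^{2|G|-2}$, so the trace maps $\m_L$ onto $\m_K$. By $V$-adic
approximation it maps $W(\m_L)$ onto $W(\m_K)$, that is, $\hH^0(G,W(\m_L))=0$.
Since $W(\cO_K)\to W(k)$ is onto, Lemma \ref{H1} gives $H^1(G,W(\m_L))=0$. As
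$G$ is a $p$-group, $W(\m_L)$ is cohomologically trivial
\cite[IX, Theorem 8]{Ser79}. Hence
\[
\hH^i(G,W(\cO_L))\simeq\hH^i(G,\Lambda)\qquad\text{for all } i .
\]
For instance, let $K$ be the unramified quadratic extension of $\Q_p$, and let
$L/K$ be the abelian extension with norm group
$p^{\Z}\times\mu_{p^2-1}\times(1+p^2\cO_K)$. Then $G\simeq(\Z/p)^2$ satisfies
the hypothesis, and $H^3(G,W(\cO_L))\simeq k$. So the analogue of Hesselholt's
conjecture fails in degree three.
\end{example}

\end{document}
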